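\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}

\title{Rota's basis conjecture up to a subpolynomial error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rota's basis conjecture, from 1989, asserts that any $n$ bases of an
$n$-dimensional vector space can be rearranged into $n$ disjoint
\emph{transversal bases}, each using one vector from every given basis.
Buci\'c, Kwan, Pokrovskiy and Sudakov found $(1/2-o(1))n$ disjoint transversal
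bases, and Montgomery and Sauermann improved this to $n-o(n)$. We prove that,
over any field, there are always $n-2^{O(\sqrt{\log n})}$ of them. In
particular, the conjecture holds for all but $n^{o(1)}$ of the required bases.
\end{abstract}

\section{Introduction}

Let $B_1,\dots,B_n$ be bases of an $n$-dimensional vector space $V$. If we pick
one vector from each $B_i$ and the picks form a basis, we call it a
\emph{transversal basis}. Several transversal bases are \emph{disjoint} if no
vector is picked twice from the same $B_i$. Rota conjectured in 1989 (see
\cite{HR94}) that there are always $n$ disjoint transversal bases. He stated
this in characteristic zero, but the question makes sense over any field, and
indeed in any matroid.

Only special cases are known. Through its connection with the Alon--Tarsi
conjecture \cite{HR94,Onn97}, work of Drisko \cite{Dri97} and Glynn
\cite{Gly10} settles the characteristic-zero case when $n=p\pm1$ for an odd
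prime $p$. Ercan \cite{Erc26} recently took the algebraic approach further,
obtaining among other things versions in which each vector is used several
times. The conjecture is also known for random bases, by Sauermann
\cite{Sau24}, and for random spanning trees, by K\"uhn \cite{Kuh26}.

For arbitrary bases, progress has been measured by the number of disjoint
transversal bases that one can guarantee. Geelen and Webb \cite{GW07} obtained
$\Omega(\sqrt n)$, Dong and Geelen \cite{DG19} obtained $\Omega(n/\log n)$, and
Buci\'c, Kwan, Pokrovskiy and Sudakov \cite{BKPS20} obtained $(1/2-o(1))n$.
Pokrovskiy \cite{Pok20} then found $n-o(n)$ disjoint partial transversal bases
of size $n-o(n)$, and Montgomery and Sauermann \cite{MS25} found $n-o(n)$
complete ones. These five results hold for all matroids. Montgomery and
Sauermann also showed that $n+o(n)$ transversal bases suffice to \emph{cover}
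all the vectors. For this covering problem, the work of Arndt, Moseley, Pruhs,
Swamy and Zlatin \cite{AMPSZ26} gives the error term
$O(n^{4/5}\log^{1/5}n)$.

Here we show that in a vector space the number of missing bases is smaller than
any fixed power of $n$.

\begin{thm}\label{thm:main}
Any $n$ bases of an $n$-dimensional vector space, over any field, have at least
$n-2^{O(\sqrt{\log n})}$ disjoint transversal bases. The implied constant is
absolute.
\end{thm}

As in \cite{AMPSZ26}, we remove almost complete transversal bases one at a
time, and try to keep the remaining vectors evenly distributed. If one does this
at random and appeals to concentration, the number of remaining vectors in a
subspace is controlled only up to about $\sqrt n$ per dimension. Instead, when a
subspace is about to become too crowded, we split the problem permanently into
that subspace and its quotient. The total cost of these splits is small,
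provided that no single step overshoots by much. Most of our work goes into
finding such a step, by a sampling lemma followed by a deterministic rounding
procedure. At the end we fill the remaining holes with the help of a small
random reserve.

\medskip
\noindent\textbf{Notation.} We write $\spn A$ for the span of $A$, and
$z(A)=\sum_{x\in A}z(x)$ for a function $z$. Logarithms written $\log$ are to
base $2$. We assume throughout that $n$ is large, and we put
\[
M=2^{\lceil\sqrt{\log n}\,\rceil},\qquad \lambda=M^7 .
\]
Note that $M$ exceeds every fixed power of $\log n$, while $M=n^{o(1)}$.

\section{Finding almost all of the transversal bases}

We regard $B_1,\dots,B_n$ as disjoint colour classes, and call the $n^2$ members
of their union $E$ \emph{elements}. Following \cite{BKPS20}, a \emph{rainbow
independent set} (RIS) is a linearly independent set of elements of distinct
colours. Our first goal is a large family of RISs whose holes are concentrated
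neither on a colour nor in a direction.

\begin{prop}\label{prop:spread}
Let $k_1\ge\lambda$, and let $U\subseteq E$ be a disjoint union of $k_1$ bases
which has $k_1$ elements of each colour. Then $U$ contains disjoint RISs
$I_1,\dots,I_m$, where $m=k_1-\lambda$, such that
\begin{itemize}
\item[(i)] each colour is missing from at most $\lambda$ of them;
\item[(ii)] $\sum_b\codim(\spn{I_b}+F)\le\lambda\codim F$ for every subspace $F$
of $V$.
\end{itemize}
\end{prop}

We prove this in Sections \ref{sec:layers}--\ref{sec:process}, and deduce
Theorem~\ref{thm:main} in Sections \ref{sec:reserve} and \ref{sec:fill}.
Besides the matroid intersection theorem and the rank formula for matroid
union, we need the following classical facts (see \cite{Sch03}).

\begin{itemize}
\item[(F1)] A finite set $S$ of vectors splits into $k$ independent sets if
$|A|\le k\dim\spn A$ for all $A\subseteq S$. It contains $k'$ disjoint bases if
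$|S\setminus A|\ge k'\codim\spn A$ for all $A\subseteq S$. If both conditions
hold, then $k'$ of the $k$ parts can be taken to be bases, since the matroid
partition algorithm never decreases the size of a part.
\item[(F2)] Matroids on a common ground set $S$, with rank functions $r_b$, have
bases which together use each element at most $\lambda$ times if
$\sum_b(r_b(S)-r_b(S\setminus Y))\le\lambda|Y|$ for all $Y\subseteq S$.
\item[(F3)] Let $f$ be an integer-valued, monotone, submodular set function with
$f(\emptyset)=0$. A \emph{base} of $f$ is an integer vector $z\ge0$ with
$z(X)\le f(X)$ for all $X$, and with equality on the whole ground set. The
increments of $f$ along any ordering of the ground set form a base. The bases
of a sum of such functions are exactly the sums of their bases.
\item[(F4)] The zeros of a nonnegative submodular function are closed under
union and intersection. Hence two points are separated by some zero if and only
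if they are separated by a member of any given maximal chain of zeros.
\end{itemize}

\subsection{Splitting into layers}\label{sec:layers}

A \emph{layering} of a spanning set of vectors is an ordered partition into
\emph{layers} $C_1,C_2,\dots$. Let $W_j=\spn{C_1\cup\dots\cup C_j}$. We view
the elements of $C=C_j$ as vectors in $V_C=W_j/W_{j-1}$. A subspace $F$ has a
\emph{trace} $F_C=((F\cap W_j)+W_{j-1})/W_{j-1}$ on each layer, and
\begin{equation}\label{eq:trace}
\sum_C\dim F_C=\dim F,\qquad\sum_C\codim F_C=\codim F .
\end{equation}
In particular, a set which is independent in each layer is independent. A layer
can be layered in turn, and the trace of a trace of $F$ is again a trace of $F$.

For $A\subseteq C$, let $r(A)$ and $t(A)$ be the dimension and codimension of
its span in $V_C$. A \emph{flat} of $C$ is the set of its elements in some
subspace of $V_C$. Put $\rho=\rho(C)=\dim V_C$. When $\rho>0$, the
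\emph{density} of $C$ is $d=d(C)=|C|/\rho$, and the \emph{slack} of $A$ is
\[
\sigma(A)=d\,r(A)-|A|=|C\setminus A|-d\,t(A).
\]

\begin{defn}
A layer is \emph{uniform} if $\sigma(A)\ge0$ for all $A$. It is
\emph{$L$-expanding} if $\sigma(A)\ge L\,r(A)t(A)/\rho$ for all $A$.
\end{defn}

So in an $L$-expanding layer, $\sigma(A)\ge\frac L2\min(r(A),t(A))$. The next
lemma is an analogue of the expander decomposition of a graph (see for example
\cite{KVV04}).

\begin{lem}\label{lem:split}
Let $L>0$, and let $C$ be a layer of dimension $\rho>0$ in which
$|A|\le a\,r(A)$ and $|C\setminus A|\ge b\,t(A)$ for all $A$. Then $C$ can be
layered so that every new layer $C'$ is $L$-expanding and satisfies
\[
b-L\ln\frac{\rho}{\rho(C')}\le d(C')\le a+L\ln\frac{\rho}{\rho(C')} .
\]
\end{lem}

\begin{proof}
We use induction on $\rho$. Since $b\le d\le a$, we may assume that $C$ is not
$L$-expanding. Choose $A$ minimising $\sigma(A)-Lr(A)t(A)/\rho$, and write
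$r=r(A)$ and $t=t(A)$. The minimum is negative, so $0<r<\rho$. Comparing $A$ with
a set $A'$ of rank $r'$ gives
\begin{align*}
|A\setminus A'|&\ge\bigl(d-L(\rho-r-r')/\rho\bigr)(r-r')
 \ge(b-Lt/\rho)(r-r')&&\text{if }A'\subseteq A,\\
|A'\setminus A|&\le\bigl(d+L(r+r'-\rho)/\rho\bigr)(r'-r)
 \le(a+Lr/\rho)(r'-r)&&\text{if }A'\supseteq A.
\end{align*}
Split $C$ into the layers $A$ and $C\setminus A$. They satisfy the hypothesis
with the parameters $(a,b-Lt/\rho)$ and $(a+Lr/\rho,b)$, respectively. As
$t/\rho\le\ln(\rho/r)$ and $r/\rho\le\ln(\rho/t)$, induction finishes the proof.
\end{proof}

We also need to know that few flats have a small complement. This is Karger's
contraction argument (see \cite{KS96}, and \cite{Qua24} for matroids).

\begin{lem}\label{lem:count}
For each integer $\alpha\ge1$, a uniform layer $C\subseteq E$ has at most
$n^{O(\alpha)}$ flats $H$ with $|C\setminus H|\le\alpha d$.
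\end{lem}

\begin{proof}
Choose elements one by one, each uniformly outside the span of the earlier ones,
until the span has codimension at most $2\alpha$. At codimension $j>2\alpha$
there are at least $jd$ choices. So a given $H$ contains all the chosen elements
with probability at least $\prod_{2\alpha<j\le\rho}(1-\alpha/j)\ge n^{-2\alpha}$.
Each outcome lies in at most $(n^2+1)^{2\alpha}$ flats.
\end{proof}

\subsection{Sampling without losing the slack}

In this subsection we pass to a small proportion of the elements, in such a way
that the error in each flat is bounded in terms of its slack. Independent
sampling would only bound it in terms of the size of the flat. The result is in
the spirit of cut sparsification \cite{BK96}. The reason it holds is that the
flats of small slack are all close to unions of classes of one random partition.

Given a flat $H$ and a partition, call a class \emph{outer} if more than half of
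it lies outside $H$, and \emph{inner} otherwise. An element is \emph{misplaced}
if it is in $H$ and in an outer class, or outside $H$ and in an inner class.

\begin{lem}\label{lem:partition}
Every uniform layer $C\subseteq E$ has a random partition such that, for each
flat $H$, the expected numbers of misplaced elements, outer classes and inner
classes are $O(\log^3n)$ times $\sigma(H)+1$, $\sigma(H)+t(H)+1$ and $r(H)$,
respectively.
\end{lem}

\begin{proof}
With a view to the minimax theorem, let $H$ be a random flat with an arbitrary
distribution, and put $\zeta=\E(\sigma(H)+1)$.

\begin{claim*}
Every nonempty $X\subseteq C$ has a subset $Y$ of size $\Omega(|X|/\log n)$ with
a partition of the following kind. The expected number of misplaced elements is
$O(\zeta\log n)$. For every flat $H$ there are at most $r(H)$ inner classes and
at most $2t(H)+2e(H)$ outer classes, where $e(H)\ge0$ and $\E e(H)\le3\zeta$.
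\end{claim*}

\begin{proof}
Let $\pi(x)=\Pr(x\notin H)$ and $A_u=\{x:\pi(x)\le u\}$. Let $J\subseteq C$ be a
basis chosen greedily, so that $J\cap A_u$ spans $A_u$ for all $u$. We have
$\int\sigma(A_u)\,du=\pi(C)-d\,\pi(J)$ and $\pi(C)=\E(\sigma(H)+d\,t(H))$.
Therefore
\begin{equation}\label{eq:levels}
\int\sigma(A_u)\,du+d\bigl(\pi(J)-\E t(H)\bigr)\le\zeta .
\end{equation}
Both terms are nonnegative, since $|J\setminus H|\ge t(H)$. Put
$\delta=2\zeta/|X|$. By averaging over $u_0$, there is a progression
$u_i=u_0+i\delta$ ($i\in\mathbb Z$) with $\sum_i\sigma(A_{u_i})\le|X|/2$.

The \emph{windows} $A_{u_i}\setminus A_{u_{i-1}}$ form a layering of $C$. View
the elements as vectors in the direct sum $V'$ of the corresponding quotients,
with rank function $r'\le r$. Note that $J$ is a basis of $V'$. If $Z$ lies in
the $i$th window, then $\sigma(A_{u_{i-1}}\cup Z)\ge0$ says that
$|Z|\le d\,r'(Z)+\sigma(A_{u_{i-1}})$. Hence the function
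\[
\phi(D)=\max_{Z\subseteq X}\bigl(|Z|-D\,r'(Z)\bigr)
\]
satisfies $\phi(0)=|X|$ and $\phi(d)\le|X|/2$. Let $Z_D$ attain the maximum,
taking $Z_1=X$. Then $\phi(0)-\phi(1)=r'(Z_1)$ and
$\phi(D)-\phi(2D)\le D\,r'(Z_D)$. So there is a power of two $D$ with
$1\le D\le d$ and $D\,r'(Z_D)=\Omega(|X|/\log n)$. By (F1) and the choice of
$Z_D$, it contains $D$ disjoint bases of its span in $V'$. Let $Y$ be their
union.

Apply Lemma~\ref{lem:split} to $Y$, inside its span in $V'$, with $a=b=D$ and
$L=D/(2\ln n)$. The resulting layers $Y_j$ are our classes. Their densities
$d_j$ lie in $[D/2,3D/2]$. Write $r_j,t_j,\sigma_j$ for the rank, codimension
and slack of $H\cap Y_j$ in $Y_j$. Each inner class has $r_j\ge1$, so there are
at most $r(H)$ of them. By expansion, the number of misplaced elements in $Y_j$
is at most
\begin{equation}\label{eq:misplaced}
d_j\min(r_j,t_j)+\sigma_j=O(\sigma_j\log n).
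\end{equation}

Let $y$ be the function equal to $1/d_j$ on $Y_j$, and let $J'\subseteq J$ be a
basis of $V'/\spn Y$. Define
\[
e(H)=y(Y\setminus H)+|J'\setminus H|-t(H)=r(H)-y(Y\cap H)-|J'\cap H|.
\]
Since $\sum_jr_j+|J'\cap H|\le r(H)$, we have $e(H)\ge\sum_j\sigma_j/d_j\ge0$.
Each outer class contributes at least $1/2$ to $y(Y\setminus H)$, so there are
at most $2t(H)+2e(H)$ of them.

The layers $Y_j$ are uniform, so $y(Z)\le r'(Z)$ for all $Z\subseteq Y$.
Equality holds for $Y$, and hence for the part of $Y$ in each window. Thus $y$
puts the same weight on each window as $J\setminus J'$ does. As $\pi$ varies by
at most $\delta$ on a window, \eqref{eq:levels} gives
\[
\E e(H)\le\pi(J)+\delta\,r'(Y)-\E t(H)\le\zeta/d+\delta|Y|/D\le3\zeta/D .
\]
So $\E\sum_j\sigma_j=O(\zeta)$, and \eqref{eq:misplaced} completes the proof.
\end{proof}

Apply the claim repeatedly to the elements not yet in a class. This takes at
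most $N=O(\log^2n)$ rounds. We obtain a partition of $C$ with at most $Nr(H)$
inner classes for every flat $H$, such that the quantity
\[
\xi(H)=\#\text{misplaced elements}
+\max\bigl(0,\#\text{outer classes}-2Nt(H)\bigr)
\]
has expectation $O(\zeta\log^3n)$. This holds for every distribution of $H$. By
the minimax theorem there is a distribution on such partitions under which
$\E\xi(H)=O((\sigma(H)+1)\log^3n)$ for every fixed $H$.
\end{proof}

We combine this with the Gram--Schmidt walk of Bansal, Dadush, Garg and Lovett
\cite{BDGL19}, in the following form.

\begin{thm}[\cite{BDGL19}]\label{thm:gsw}
Let $(v_x)_{x\in U}$ be finitely many vectors of norm at most $1$ in a Euclidean
space, and let $p\in[0,1]$. There is a random set $S\subseteq U$ such that
$v=\sum_{x\in S}v_x-p\sum_{x\in U}v_x$ satisfies
$\Pr(|v\cdot\psi|>a\|\psi\|)\le2e^{-\Omega(a^2)}$ for every vector $\psi$ and
every $a>0$.
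\end{thm}

\begin{lem}\label{lem:sample}
Let $U\subseteq E$ have a layering into uniform layers of density at least
$M^6$, and let $M^{-2}\le p\le1$. There is $S\subseteq U$ such that, for every
layer $C$, flat $H$ of $C$ and colour $c$,
\begin{align*}
\bigl||(S\cap C)\setminus H|-p|C\setminus H|\bigr|&\le p\sigma(H)+M^3t(H),\\
|S\cap H|-p|H|&\le p\sigma(H)+M^3r(H),\\
\bigl||S\cap B_c|-p|U\cap B_c|\bigr|&\le M^3 .
\end{align*}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:partition} to each layer. Take one coordinate for each pair
$(\Pi,Y)$, where $\Pi$ is a partition of a layer and $Y$ is a class of $\Pi$.
Let $u_x$ be the unit vector with entry $\sqrt{\Pr(\Pi)}$ at $(\Pi,Y)$ if
$x\in Y$, and $0$ otherwise. Take further coordinates for the elements and for
the colours. Apply Theorem~\ref{thm:gsw} to
$v_x=(u_x,\mathbf e_x,\mathbf e_c)/\sqrt3$, where $c$ is the colour of $x$ and
the $\mathbf e$'s are standard unit vectors. The third inequality then holds for
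all colours with high probability.

Let $H\ne C$ be a flat, with slack $\sigma$ and codimension $t$. Let $\psi$ have
entry $\sqrt{\Pr(\Pi)}$ at $(\Pi,Y)$ if $Y\subseteq C$ is outer, and $0$
otherwise. Then $\|\psi\|^2$ is the expected number of outer classes. For
$x\in C$, the product $u_x\cdot\psi$ is the probability that the class of $x$ is
outer. So $\psi'(x)=\mathbf 1_{C\setminus H}(x)-u_x\cdot\psi$ has absolute value
equal to the probability that $x$ is misplaced, and it vanishes outside $C$.
Thus $\mathbf 1_{C\setminus H}(x)=v_x\cdot\sqrt3(\psi,\psi',0)$, and the last
vector has squared norm $O((\sigma+t)\log^3n)$.

Since $|C\setminus H|=(t+\sigma/d)d$, Lemma~\ref{lem:count} and a union bound
show that with high probability the left side of the first inequality is always
at most
\[
\sqrt{M(\sigma+t)(t+\sigma/d)}\le\frac p2(\sigma+t)+\frac M{2p}(t+\sigma/d)
\le p\sigma+M^3t .
\]
The second inequality is proved in the same way, using inner classes and the
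fact that a layer has at most $n^{2r}$ flats of rank $r$.
\end{proof}

\subsection{Rounding a sample to an RIS}

Suppose that our sample is roughly a union of $k_0$ bases, with roughly $k_0$
elements of each colour. Matroid intersection finds a large RIS in it, but this
RIS could have far too many elements outside a flat of small codimension and
small slack. The next lemma avoids this. It also lets us steer the holes away
from chosen colours and directions.

Fix a layering, subspaces $0=F_0\subseteq F_1\subseteq\dots\subseteq F_s$ of
$V$, and coefficients $\gamma_c,\alpha_{C,i}\ge0$. For a set $J$ of elements,
define
\[
\cost(J)=\sum_c\gamma_c\bigl(1-|J\cap B_c|\bigr)
+\sum_C\sum_{i=0}^s\alpha_{C,i}\codim\bigl(\spn{J\cap C}+(F_i)_C\bigr),
\]
where the codimensions are taken in $V_C$.

\begin{lem}\label{lem:round}
Let $k_0\le n$ be a power of two, and let $q$ be even with $2\le q\le k_0$. Let
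$S$ be the disjoint union of $J_1,\dots,J_{k_0}$. Suppose that $S$ has at most
$k_0$ elements of each colour, and that in each layer all the $J_a$ are
independent and at least $k_0-q$ of them are bases. Then there is an RIS
$I\subseteq S$, independent in each layer, such that $\cost(I)$ is at most the
average of the $\cost(J_a)$, and
\begin{equation}\label{eq:thin}
|(I\cap C)\setminus H|\le M\Bigl(|(S\cap C)\setminus H|-(k_0-q)t(H)
+(M+q)t(H)\log n\Bigr)
\end{equation}
for every layer $C$ and every flat $H$ of $C$.
\end{lem}

The outer structure of the proof is classical: we round one binary digit at a
time \cite{LSV86}, along alternating trails \cite{Gab76}. The new point is the
rule for continuing a trail, which uses an auxiliary vector that we call a
ledger.

\begin{proof}
There is one round for each $k=k_0,k_0/2,\dots,2$. Write $\kappa=\max(k-q,0)$.
At the start of round $k$ we have a refinement of the layering, whose layers we
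call \emph{blocks}, and a list of $k$ subsets of $S$, possibly overlapping, such
that:
\begin{itemize}
\item in each block, all the sets are independent and at least $\kappa$ are
bases;
\item each colour occurs at most $k$ times in the list;
\item the average cost in the list is at most that of the $J_a$.
\end{itemize}
Here the cost is computed with the blocks as layers, each inheriting the
coefficients of its original layer. By \eqref{eq:trace}, this is an upper bound
for the original cost. Round $k$ will produce such a list for $k/2$, and $I$
will be the single set that remains at the end. Blocks of dimension zero contain
no element of the list, and we ignore them.

\medskip\noindent\emph{Encoding the list.} Put $F_{s+1}=V$. Give each block $B$
its own extra points $1,\dots,s+1$. For $A\subseteq B$ and a set $P$ of these
points, define
\[
f^0(A\cup P)=r(A),\qquad
f^+(A\cup P)=\dim\bigl(\spn A+(F_{\max P})_B\bigr),\qquad
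f=\kappa f^0+(k-\kappa)f^+,
\]
where $\max\emptyset=0$. These functions are submodular, and $f$ takes even
values. A base of $f^+$ consists of an independent set $J\subseteq B$ together
with numbers $h_1,\dots,h_{s+1}$, and these satisfy
\begin{equation}\label{eq:extra}
\sum_{j>i}h_j\ge\codim\bigl(\spn J+(F_i)_B\bigr)\qquad(0\le i\le s).
\end{equation}
Conversely, by (F3), every independent $J$ extends to a base with equality in
\eqref{eq:extra}: list $J$ first, and then $1,\dots,s+1$. Summing over our list
gives a base $z$ of $f$ in each block.

Group the coordinates of $z$ into \emph{lines}. Each colour $c$ is a line, with
price $-\gamma_c$. The extra point $j$ of a block $B$ is a line on its own, with
price $\sum_{i<j}\alpha_{B,i}$. The total cost of the list is
\begin{equation}\label{eq:price}
k\sum_c\gamma_c+\sum_{\text{lines }\ell}\text{price}(\ell)\,z(\ell).
\end{equation}

Call $X$ \emph{tight} if $z(X)=f(X)$. In each block we maintain a maximal chain
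of tight sets, whose consecutive differences we call \emph{pieces}. The elements
in a piece form a new, smaller block. Write $z$ as a sum of $\kappa$ bases of
$f^0$ and $k-\kappa$ bases of $f^+$, using (F3). Every summand is tight on the
chain. In particular, the first $\kappa$ summands are bases in every new block.

\begin{claim*}
If $(J,h)$ is a base of $f^+$ that is tight on the chain, then $J$ is
independent in each new block. Moreover, for every $i$, the sum of
$\codim(\spn{J\cap B'}+(F_i)_{B'})$ over the new blocks $B'\subseteq B$ equals
$\codim(\spn J+(F_i)_B)$.
\end{claim*}

\begin{proof}
Work in $V_B$, and write $F_i$ for its trace. Let $X=A\cup P$ be in the chain,
and let $j=\max P$. Compare the equality for $X$ with the inequalities for
$(J\cap A)\cup P$ and $J\cup X$. We find that $J\cap A$ spans $A$ modulo $F_j$,
and that $J\setminus A$ is independent modulo $\spn A+F_j$. The latter gives
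independence in the new blocks. The former persists modulo $F_i$ for $i\ge j$,
and the latter for $i\le j$. In either case, for the next block
$B'=A'\setminus A$, the rank of $J\cap B'$ modulo $\spn A+F_i$ equals
$\dim(\spn{J\cap A'}+F_i)-\dim(\spn{J\cap A}+F_i)$. Sum along the chain and use
\eqref{eq:trace}.
\end{proof}

\noindent\emph{Making $z$ even.} A \emph{move} adds $1$ to an odd coordinate $x$
and subtracts $1$ from another odd coordinate $x'$ in the same piece, its
\emph{partner}. Each piece has even total, so a partner always exists. By (F4),
no tight set separates $x$ from $x'$. Hence $z$ remains a base and tight sets
remain tight. After each move we extend the chain to a maximal one again.

We now order the moves, allowing any choice of partners. Let
$\ell_1,\dots,\ell_{2a}$ be the lines of odd total, in increasing order of
price. For $1\le i<a$, add a dummy piece with two odd coordinates, one in
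$\ell_{2i}$ and one in $\ell_{2i+1}$. If $a>0$, begin by raising an odd
coordinate of $\ell_1$. After each move, raise an odd coordinate in the line of
the partner, for as long as one exists. By parity, this trail ends in
$\ell_{2a}$. Then start further trails anywhere, until all coordinates are even.
Each of these ends in the line where it began.

Now discard the dummies. The total of $\ell_1$ has risen by $1$, and that of
$\ell_{2a}$ has fallen by $1$. Each pair $\ell_{2i},\ell_{2i+1}$ has traded one
unit, and all other totals are unchanged. So \eqref{eq:price} has not increased.
As $k$ is even, each colour still has total at most $k$. The vector $z/2$ is a
base of $f/2$ and is tight on the chain. Decompose it by (F3). By
\eqref{eq:extra} and the claim, we obtain a list of $k/2$ sets with the three
required properties for the new blocks.

\medskip\noindent\emph{Choosing partners.} A block of dimension $\rho$ has
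\emph{generation} $\lfloor\log_M(n/\rho)\rfloor$, which is at most $\log M$. At
the start of a round every block opens a new \emph{ledger}. When a block splits,
the parts of the same generation continue to use its ledger, and each part of a
later generation opens its own. Note that at most $M$ pairwise disjoint blocks
can ever use the same ledger.

The ledger opened by $B$ is an integer vector $w$ on $B$, initially equal to the
current restriction of $z$. We will always have
\begin{equation}\label{eq:ledger}
w(B\setminus A)\ge\kappa\,t(A)\qquad\text{for all }A\subseteq B,
\end{equation}
with $t$ measured in $V_B$. This holds at first because $z$ contains $\kappa$
bases of $V_B$. Two elements are in the same \emph{cell} if no set with equality
in \eqref{eq:ledger} separates them.

Suppose that an element $x$ is to be raised. If another odd element $x'$ lies in
the same current block and the same cell of that block's ledger, take it as the
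partner, decrease $w(x)$ by $1$ and increase $w(x')$ by $1$. We call such a move
\emph{regular}. It preserves \eqref{eq:ledger} and all equalities in it, so
cells only become finer. Otherwise call $x$ \emph{stranded}, take any partner,
and leave $w$ alone. When an extra point is raised, we also take any partner and
leave $w$ alone.

\medskip\noindent\emph{Proof of \eqref{eq:thin}.} Fix an original layer $C$ and
a flat $H$ of $C$, and put $t=t(H)$. For a block $B\subseteq C$, let $\tau(B)$
be the codimension of the trace of $\spn H\subseteq V_C$ on $B$. Define its
\emph{excess} to be
\[
e(B)=z(B\setminus H)-\kappa\,\tau(B)\ge0 .
\]
Both $\tau$ and $e$ are additive when a block splits.

\begin{claim*}
Suppose that $B$ has excess $e$ when it opens a ledger. Then the moves made in
the blocks using this ledger increase $z(C\setminus H)$ by at most $e+M\tau(B)$
in total.
\end{claim*}

\begin{proof}
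Let $w$ be the final state of the ledger. The regular moves contribute exactly
$e+\kappa\tau(B)-w(B\setminus H)$. The other moves contribute at most the number
of stranded elements outside $H$. So it suffices to bound this number by
$w(B\setminus H)-\kappa\tau(B)+M\tau(B)$, which we do cell by cell.

By (F4), the final cells are the sets $D_i=A_i\setminus A_{i-1}$, where
$A_0\subset A_1\subset\dots\subset B$ is a maximal chain with equality in
\eqref{eq:ledger} and $A_{-1}=\emptyset$. They form a layering of $B$, so
$\sum_i\tau(D_i)=\tau(B)$. Comparing \eqref{eq:ledger} for
$A_{i-1}\cup(D_i\cap H)$ with the equality for $A_i$ gives
$w(D_i\setminus H)\ge\kappa\tau(D_i)$.

A stranded element keeps its initial ledger value, which is odd and so at least
$1$. If $\tau(D_i)=0$, we therefore bound the number of stranded elements in
$D_i\setminus H$ by $w(D_i\setminus H)$. If $\tau(D_i)\ge1$, it is enough to
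bound it by $M$. When an element of $D_i$ is stranded, no other odd element of
$D_i$ is in its block. So the blocks in which the elements of $D_i$ are stranded
are pairwise disjoint, and there are at most $M$ of them.
\end{proof}

Let $Z$ be the sum of $2^{-j}e(B)$ over the current blocks $B\subseteq C$, where
$j$ is the generation of $B$. In one round, let $a_j$ and $a_j'$ be the total
excess of generation $j$ at the start and after the last move. Let $b_j$ and
$b_j'$ be the total excess that enters and leaves generation $j$ through splits.
The claim gives $a_j'+b_j'\le2(a_j+b_j)+Mt$. Excess only passes to later
generations, so $2\sum_j2^{-j}b_j\le\sum_j2^{-j}b_j'$. Hence
$\sum_j2^{-j}a_j'\le2\sum_j2^{-j}a_j+2Mt$.

Next $z$ is halved, and $\kappa$ is replaced by a number that is at least
$(\kappa-q)/2$. Altogether $Z$ increases by at most $(M+q)t$ in each round.
Initially $Z\le|(S\cap C)\setminus H|-(k_0-q)t$. At the end $\kappa=0$, so
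$Z\ge|(I\cap C)\setminus H|/M$. This proves \eqref{eq:thin}.
\end{proof}

\subsection{Removing one RIS at a time}\label{sec:process}

We now put the preceding lemmas together. Sampling shrinks the slack by more
than the factor $M$ lost in rounding, so that removing the resulting RIS from an
expanding layer leaves it uniform.

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Put $L=M^6$. We take one step for each $k=k_1,k_1-1,\dots,\lambda+1$, and we let
$U$ denote the set of elements not yet removed. Before each step, $U$ will have
a layering into $L$-expanding layers satisfying
\begin{equation}\label{eq:lower}
d(C)\ge k-L\ln(n/\rho(C)).
\end{equation}
We control densities and colours from above by the potential
\[
\Psi=\sum_C\rho(C)^2e^{(d(C)-k)/L}+\sum_ce^{(|U\cap B_c|-k)/L}.
\]
Applying Lemma~\ref{lem:split} to a uniform layer, with $a=b=d$, preserves
\eqref{eq:lower} and does not increase $\Psi$. We begin by applying it to $U$,
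so that initially $\Psi\le2n^2$. We will show that step $k$ multiplies $\Psi$ by
at most $1+O(\log^2n/k)$. So we may assume inductively that, for some
$\Delta=\Theta(L\log^3n)$, all the numbers $d(C)$ and $|U\cap B_c|$ lie within
$\Delta/2$ of $k$. Since $|U\cap B_c|-k$ is the number of removed RISs that miss
the colour $c$, this gives (i).

For (ii), let $h(F)=\sum\codim(\spn I+F)$, summed over the RISs removed so far.
Put $\lambda_0=L\log^6n$ and $s=\lceil\log n\rceil+1$. On the lattice of
subspaces, $h$ is supermodular and $\codim$ is modular. So for each $i\ge1$ the
function $h(F)-i\lambda_0\codim F$ has a smallest maximiser $F_i$. Let
$\mu_i\ge0$ be the maximum.

If $\phi$ and $\phi'$ are supermodular and $\phi'-\phi$ is decreasing, then
their smallest maximisers satisfy $F'\subseteq F$. Indeed
$\phi(F\cap F')\ge\phi(F')$, so $F\cap F'$ maximises $\phi'$. It follows that
$F_1\subseteq F_2\subseteq\cdots$, and that each $F_i$ can only shrink from one
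step to the next.

\medskip\noindent\emph{One step.} Let $k^+\ge k$ be the largest of the numbers
$d(C)$ and $|U\cap B_c|$. Choose $p\in[M^{-2},3M^{-2}]$ so that $k_0=pk^++M^3$
is a power of two. Let $q$ be the least even integer that is at least
$p\Delta+2M^3$. Then $q=O(M^4\log^3n)$ and $q\le k_0\le n$. Take $S$ from
Lemma~\ref{lem:sample}. It has at most $k_0$ elements of each colour, and for
each flat $H$ of a layer $C$,
\[
|S\cap H|\le k_0r(H),\qquad
(k_0-q)t(H)\le|(S\cap C)\setminus H|\le k_0t(H)+2p\sigma(H).
\]
So (F1) provides sets $J_1,\dots,J_{k_0}$ as in Lemma~\ref{lem:round}.

Let $\omega_C$ and $\omega_c$ be the terms of $\Psi$ divided by $\Psi$, and
define
\begin{align*}
\theta_0(J)&=\sum_C\omega_C\frac{t(J\cap C)}{\rho(C)}
 +\sum_c\omega_c\bigl(1-|J\cap B_c|\bigr),\\
\theta_i(J)&=\sum_C\codim\bigl(\spn{J\cap C}+(F_i)_C\bigr)\qquad(1\le i\le s).
\end{align*}
By Lemma~\ref{lem:sample}, the average of $\theta_0(J_a)$ is at most
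\[
\frac1k\Bigl(2M^5+\sum_C\omega_C\bigl(k^+-d(C)\bigr)
+\sum_c\omega_c\bigl(k^+-|U\cap B_c|\bigr)\Bigr)=O\Bigl(\frac{L\log n}k\Bigr),
\]
because a layer or colour falling $x$ short of $k^+$ has weight at most
$n^2e^{-x/L}$. For $i\ge1$, the average of $\theta_i(J_a)$ is at most
$(q/k_0)\codim F_i=O(\Delta/k)\codim F_i$.

Divide each of $\theta_0,\dots,\theta_s$ by the bound on its average, omitting
those $\theta_i$ with $F_i=V$ (they vanish). Apply Lemma~\ref{lem:round} with
the sum as the cost. All the terms are nonnegative on an RIS, so we obtain an
RIS $I$ with
\begin{equation}\label{eq:step}
\theta_0(I)=O\Bigl(\frac{L\log^2n}k\Bigr),\qquad
\codim(\spn I+F_i)\le\theta_i(I)=O\Bigl(\frac{\Delta\log n}k\Bigr)\codim F_i .
\end{equation}
Moreover, \eqref{eq:thin} gives
$|(I\cap C)\setminus H|\le\sigma(H)/2+Lt(H)/4$. We claim that
\begin{equation}\label{eq:valid}
|(I\cap C)\setminus H|\le\sigma(H)+t(H)\,|I\cap C|/\rho(C).
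\end{equation}
If $t(H)\le r(H)$, this holds because $\sigma(H)\ge Lt(H)/2$. Otherwise
$\sigma(H)\ge r(H)$, and the right side is at least $|I\cap C|$.

Now \eqref{eq:valid} says exactly that $C\setminus I$ spans $V_C$ and is
uniform, with density $d(C)-1+t(I\cap C)/\rho(C)$. So when we remove $I$ and
decrease $k$ by $1$, \eqref{eq:lower} is preserved and $\Psi$ is multiplied by
at most $1+2\theta_0(I)/L=1+O(\log^2n/k)$. We complete the step by applying
Lemma~\ref{lem:split} to every layer.

\medskip\noindent\emph{Proof of (ii).} Initially $\mu_i=0$ and $F_i=V$. If a
step replaces $F_i$ by $F_i'$, then $\mu_i$ increases by at most
\[
\codim(\spn I+F_i')\le\codim(\spn I+F_i)+\codim F_i'-\codim F_i .
\]
Sum over all steps, using \eqref{eq:step} and the fact that $\codim F_i$ never
decreases. At the end, for $i\le s$, we have
$\mu_i\le O(L\log^5n)\codim F_i\le\frac12\lambda_0\codim F_i$. On the other
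hand, evaluating the $i$th function at $F_{i+1}$ gives
$\mu_i\ge\lambda_0\codim F_{i+1}$. So $\codim F_{s+1}\le2^{-s}n<1$, and
$\mu_{s+1}=0$. This means that
$h(F)\le(s+1)\lambda_0\codim F\le\lambda\codim F$ for all $F$.
\end{proof}

\subsection{Setting aside a reserve}\label{sec:reserve}

To complete the RISs we will need some spare elements. Put $g=\lambda^4$ and
$K=\lambda^{13}$. For a set $P$ of colours, write $B_P=\bigcup_{c\in P}B_c$.
Call $(P,F)$ \emph{admissible} if $P$ is nonempty, $F$ is a proper subspace of
$V$, and
\[
n-|P|\le10\codim F,\qquad\dim F\le10|P|.
\]
Since every colour class is a basis, we always have
$|B_P\setminus F|\ge|P|\codim F$.

\begin{lem}\label{lem:reserve}
There are $\lambda^9$ disjoint subsets of $E$, called \emph{stores}, whose union
$R$ has size at most $2Kn$, such that:
\begin{itemize}
\item[(a)] $|(Q\cap B_P)\setminus F|\ge g|P|\codim F/(2n)$ for every store $Q$
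and admissible $(P,F)$;
\item[(b)] $E\setminus R$ contains a disjoint union of $k_1=n-2K$ bases which
has $k_1$ elements of each colour.
\end{itemize}
\end{lem}

\begin{proof}
Consider the sets $X=B_P\setminus F$ with $(P,F)$ admissible. We claim that they
all have size at least $n/20$, and that at most $n^{O(\alpha)}$ of them have
size at most $\alpha n$, for $\alpha\ge1$. If $|P|\ge n/20$, then
$n-|P|\le10\codim F\le200\alpha$, and for each $P$ we apply
Lemma~\ref{lem:count} to $B_P$. Otherwise $\codim F\ge n/2$, so $|P|\le2\alpha$,
and $X$ is determined by $P$ and a basis of $B_P\cap F$, which has at most
$20\alpha$ elements. This proves the claim.

Assign the elements independently to at most one store each, using each store
with probability $g/n$. By the Chernoff bound, with high probability
$|Q\cap X|\ge g|X|/(2n)$ and $|R\cap X|\le2K|X|/n$ for all $Q$ and all the above
$X$. This gives (a) and the bound on $|R|$.

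For (b), apply the matroid intersection theorem on $E\setminus R$ to the
$k_1$-fold union of the linear matroid and the matroid allowing $k_1$ elements
of each colour. It suffices to show that
$|B_P\setminus(F\cup R)|\ge k_1(|P|-\dim F)$ whenever $|P|>\dim F$. Such a pair
is admissible, so the left side is at least
$(1-2K/n)|P|\codim F\ge k_1(|P|-\dim F)$.
\end{proof}

The next lemma shows that a partly used store can still replace almost any
element of a transversal basis, along a short cycle of swaps.

\begin{lem}\label{lem:replace}
Let $T$ be a transversal basis, let $Q$ be a store, and let
$T\cap Q\subseteq D\subseteq Q$ with $|D|\le n/1000$. There is a set
$Z=Z(T,Q,D)\subseteq T$ with $|Z|\le|D|$ and the following property. For every
$N\subseteq T\setminus Z$ with $|N|\le\lambda^2$, there is a transversal basis
$T'\subseteq(T\setminus N)\cup(Q\setminus D)$ with $|T'\setminus T|\le\lambda^3$.
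\end{lem}

\begin{proof}
Given $Z\subseteq T$, let $P$ be a nonempty set of colours not appearing in $Z$,
and let $F\supseteq Z$ be a subspace of codimension $t\ge1$. Call $(P,F)$ an
\emph{obstruction} of size $v=\min(|P|,t)$ if
\[
|P|+t+v\ge n-|Z|\qquad\text{and}\qquad
|((Q\setminus D)\cap B_P)\setminus F|<gv/100 .
\]
Start with $Z=\emptyset$. While there is an obstruction of size at most $n/100$,
enlarge $Z$ as follows. If $v=|P|$ (type 1), add the elements of $T$ with
colours in $P$. Otherwise (type 2), add the at most $2t$ elements of
$T\setminus Z$ with colours outside $P$, and also $t$ elements of $T$ that are
independent modulo $F$. Let $a$ and $b$ be the total sizes of the obstructions
of types 1 and 2 used so far, so that $|Z|\le a+3b$.

We claim that $\max(a,b)\le5|D|/g$ after every step. By induction we may assume
that $\max(a,b)\le n/50$. If $a\ge b$, let $P^*$ be the union of the sets $P$
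and let $F^*$ be the sum of the spaces $F$, over the steps of type 1. Then
$|P^*|=a$ and $\dim F^*\le|Z|+2a\le6a$. If $b>a$, let $P^*$ be the set of
colours not appearing in $Z$, and let $F^*$ be the intersection of the spaces
$F$ over the steps of type 2. Then $n-|P^*|\le4b$. Also $\codim F^*=b$, since
each of these spaces has a complement contained in all the later ones. In both
cases $(P^*,F^*)$ is admissible, and Lemma~\ref{lem:reserve}(a) gives
\[
\tfrac14g\max(a,b)\le|(Q\cap B_{P^*})\setminus F^*|
\le|D|+\tfrac1{100}g\max(a,b).
\]
This proves the claim. So the procedure stops, with $|Z|\le|D|$. An obstruction
of size $v>n/100$ would now be admissible, with $\max(|P|,t)\ge n/4$. It would
therefore satisfy $gv/8-|D|<gv/100$, which is false. Thus there are no
obstructions at all.

We remove the elements of $N$ one at a time. Let $T'\supseteq Z$ be the current
transversal basis, and let $Q'$ consist of the elements of $Q\setminus D$ not
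used so far. We will use at most $\lambda^3<g/100$ in all. Form a digraph on the
$n'=n-|Z|$ colours not appearing in $Z$, with an arc $c\to c'$ if some element
of $Q'\cap B_c$ has a nonzero $c'$-coordinate in the basis $T'$. Suppose that
there is no arc from $P$ to $P'$, where both sets are nonempty. Then
$Q'\cap B_P$ lies in $F=\spn{T'\setminus B_{P'}}$. Since $(P,F)$ is not an
obstruction,
\[
|P|+|P'|+\min(|P|,|P'|)<n'.
\]
In particular every colour has an incoming arc. Also, whenever the radius of an
out-ball is increased by one, either the ball doubles or its complement halves.
So every colour lies on a directed cycle of length at most $2\log n+2$.

Take a shortest cycle $c_0\to c_1\to\dots\to c_j=c_0$ through the colour of the
element to be removed, and let $y_i\in Q'\cap B_{c_i}$ give the arc
$c_i\to c_{i+1}$. The coordinates of $y_0,\dots,y_{j-1}$ at $c_1,\dots,c_j$ form
a triangular matrix with nonzero diagonal. So we can substitute these elements
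for the elements of $T'$ with the same colours. Altogether we use at most
$\lambda^2(2\log n+2)\le\lambda^3$ elements.
\end{proof}

\subsection{Filling the holes}\label{sec:fill}

Like Montgomery and Sauermann \cite{MS25}, we use randomness to pass from RISs
to transversal bases. We first complete the RISs independently, by random
instances of the simple swaps of \cite{BKPS20}, ignoring disjointness. The
resulting overlaps are so scattered that Lemma~\ref{lem:replace} removes them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the stores from Lemma~\ref{lem:reserve}. Apply
Proposition~\ref{prop:spread} to the set in part (b), obtaining disjoint RISs
$I_1,\dots,I_m\subseteq E\setminus R$ with $m=n-2K-\lambda$. By (ii) and (F2),
for each colour $c$ there are sets $Y_{b,c}\subseteq B_c$ such that $Y_{b,c}$ is
a basis modulo $\spn{I_b}$, and each element lies in at most $\lambda$ of them.

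\medskip\noindent\emph{Random completion.} Independently for each $b$, start
with $I=I_b$ and go through its missing colours in a fixed order. Let $c$ be the
next one, and let $j=n-|I|$. There is an injection
$\phi\colon B_c\cap\spn I\to I$ such that replacing $\phi(y)$ by $y$ preserves
independence. (Take a nonzero term of a nonzero maximal minor of the coordinate
matrix; see also \cite{Bru69}.) \emph{Pick} a uniformly random $y\in B_c$. If
$y\notin\spn I$, add it to $I$. Otherwise replace $\phi(y)$ by $y$, which does
not change $\spn I$. Let $c'$ be the colour of $\phi(y)$, and choose $j$
elements of $Y_{b,c'}$ forming a basis modulo $\spn I$. \emph{Pick} one of them
uniformly at random and add it to $I$. In both cases $I$ remains an RIS and
gains the colour $c$. Let $T_b$ be the transversal basis that results.

Fix $X\subseteq E$. Given the history before a step, its first pick lies in $X$
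with probability $|X\cap B_c|/n$. It has a second pick in $X$ with probability
at most $\sum_{c'}|X\cap Y_{b,c'}|/(nj)$. Summed over all steps and all $b$,
these bounds total at most $\lambda|X|/n$ and $\lambda(1+\ln n)|X|/n$,
respectively. The Chernoff bound now shows that, for $a\ge1$,
\begin{equation}\label{eq:picks}
|X|\le an\quad\Longrightarrow\quad
\Pr(\text{more than }a\lambda^2\text{ picks lie in }X)\le e^{-a\lambda}.
\end{equation}
The same holds if we condition on the outcomes for some indices $b$ and count
only the picks for the others.

Let $N_b$ be the set of elements of $T_b$ that were picked for some index other
than $b$. The sets $T_b\setminus N_b$ are pairwise disjoint. By
\eqref{eq:picks}, with high probability each $N_b$ has size at most $\lambda^2$,
each element is picked at most $\lambda^2$ times, and at most $2K\lambda^2$
picks lie in $R$.

Say that $b$ is \emph{blocked} by $(Q,D)$ if $Z(T_b,Q,D)$ is defined and meets
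$N_b$. We claim that with high probability each pair $(Q,D)$ blocks at most
$\lambda^5|D|$ indices. This is trivial for $D=\emptyset$. Otherwise, let
$\mathcal B$ be the set of indices with a given value of a given binary digit.
Condition on the outcomes for $\mathcal B$, and apply \eqref{eq:picks} with
$a=|D|$ to $X=\bigcup_{b\in\mathcal B}Z(T_b,Q,D)$. There are at most $n^{2a}$
pairs $(Q,D)$ with $|D|=a$. So with high probability, for all $\mathcal B$, $Q$
and $D$, at most $\lambda^2|D|$ picks for indices outside $\mathcal B$ lie in
$X$. Any two indices differ in some digit, and each element is in at most
$\lambda^2+1$ of the $T_b$. Hence $O(\lambda^4|D|\log n)$ indices are blocked,
which proves the claim. Fix an outcome with all these properties.

\medskip\noindent\emph{Removing the overlaps.} We use the stores one after
another. Suppose that $m'\ge\lambda^8K$ indices are still untreated. Take a new
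store $Q$, and let $D$ be the set of picks in $Q$, so that
$|D|\le2K\lambda^2\le m'/(6\lambda^5)$. Repeat the following
$\lfloor m'/(6\lambda^8)\rfloor$ times. Choose an untreated index $b$ that is
not blocked by $(Q,D)$, replace $T_b$ by the transversal basis given by
Lemma~\ref{lem:replace} with $N=N_b$, and add its new elements to $D$. We always
have $|D|\le m'/(3\lambda^5)$, so at most $m'/3$ indices are blocked and a
suitable $b$ exists.

The treated bases are pairwise disjoint. Each store treats a proportion at least
$1/(12\lambda^8)$ of the remaining indices, and there are $\lambda^9$ stores. So
we reach a point where fewer than $\lambda^8K$ indices are untreated. We have
then found at least
\[
n-2K-\lambda-\lambda^8K\ge n-\lambda^{22}=n-2^{O(\sqrt{\log n})}
\]
disjoint transversal bases.
\end{proof}

\section{Concluding remarks}

We have found all but $n^{o(1)}$ of the transversal bases that Rota's conjecture
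asks for, but the conjecture itself remains open. The shape of our error term
comes from a single trade-off in Lemma~\ref{lem:round}. Sharing a ledger among
$M$ blocks costs an additive $M$ per dimension, while each of the
$\log n/\log M$ generations costs a factor of two. Every other loss is
polynomial in these quantities and $\log n$. A version of \eqref{eq:thin} with a
power of $\log n$ in place of $M$ would therefore give a polylogarithmic error.
An exact solution would need a further idea, since most of our reserve is never
used.

Unlike the results of \cite{BKPS20,MS25}, Theorem~\ref{thm:main} does not cover
non-representable matroids. The obstacle is the choice of the nested subspaces
$F_i$ in Section~\ref{sec:process}, which record the directions in which holes
have accumulated. This choice relies on the modular law, whereas in a general
matroid two hyperplanes may have very small intersection. It would be
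interesting to find a substitute.

\begin{thebibliography}{99}

\bibitem{AMPSZ26} S.~Arndt, B.~Moseley, K.~Pruhs, C.~Swamy and M.~Zlatin,
\emph{Approximation algorithms for matroid-intersection coloring with
applications to Rota's basis conjecture}, arXiv:2604.03735 (2026).

\bibitem{BDGL19} N.~Bansal, D.~Dadush, S.~Garg and S.~Lovett, \emph{The
Gram--Schmidt walk: a cure for the Banaszczyk blues}, Theory Comput.
\textbf{15} (2019), Article 21.

\bibitem{BK96} A.~A. Bencz\'ur and D.~R. Karger, \emph{Approximating $s$-$t$
minimum cuts in $\tilde O(n^2)$ time}, Proc. 28th ACM Symposium on Theory of
Computing (1996), 47--55.

\bibitem{Bru69} R.~A. Brualdi, \emph{Comments on bases in dependence
structures}, Bull. Austral. Math. Soc. \textbf{1} (1969), 161--167.

\bibitem{BKPS20} M.~Buci\'c, M.~Kwan, A.~Pokrovskiy and B.~Sudakov,
\emph{Halfway to Rota's basis conjecture}, Int. Math. Res. Not. (2020), no.~21,
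8007--8026.

\bibitem{DG19} S.~Dong and J.~Geelen, \emph{Improved bounds for Rota's basis
conjecture}, Combinatorica \textbf{39} (2019), 265--272.

\bibitem{Dri97} A.~A. Drisko, \emph{On the number of even and odd Latin squares
of order $p+1$}, Adv. Math. \textbf{128} (1997), 20--35.

\bibitem{Erc26} E.~Ercan, \emph{Linear saturation for Rota's basis conjecture in
every rank, and two copies in almost every even rank}, arXiv:2612.11180 (2026).

\bibitem{Gab76} H.~N. Gabow, \emph{Using Euler partitions to edge color
bipartite multigraphs}, Internat. J. Comput. Inform. Sci. \textbf{5} (1976),
345--355.

\bibitem{GW07} J.~Geelen and K.~Webb, \emph{On Rota's basis conjecture}, SIAM J.
Discrete Math. \textbf{21} (2007), 802--804.

\bibitem{Gly10} D.~G. Glynn, \emph{The conjectures of Alon--Tarsi and Rota in
dimension prime minus one}, SIAM J. Discrete Math. \textbf{24} (2010), 394--399.

\bibitem{HR94} R.~Huang and G.-C. Rota, \emph{On the relations of various
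conjectures on Latin squares and straightening coefficients}, Discrete Math.
\textbf{128} (1994), 225--236.

\bibitem{KVV04} R.~Kannan, S.~Vempala and A.~Vetta, \emph{On clusterings: good,
bad and spectral}, J. ACM \textbf{51} (2004), 497--515.

\bibitem{KS96} D.~R. Karger and C.~Stein, \emph{A new approach to the minimum
cut problem}, J. ACM \textbf{43} (1996), 601--640.

\bibitem{Kuh26} M.~K\"uhn, \emph{Rota's basis conjecture for random trees},
arXiv:2612.13854 (2026).

\bibitem{LSV86} L.~Lov\'asz, J.~Spencer and K.~Vesztergombi, \emph{Discrepancy
of set-systems and matrices}, European J. Combin. \textbf{7} (1986), 151--160.

\bibitem{MS25} R.~Montgomery and L.~Sauermann, \emph{Asymptotically-tight
packing and covering with transversal bases in Rota's basis conjecture},
arXiv:2508.05601 (2025).

\bibitem{Onn97} S.~Onn, \emph{A colorful determinantal identity, a conjecture of
Rota, and Latin squares}, Amer. Math. Monthly \textbf{104} (1997), 156--159.

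\bibitem{Pok20} A.~Pokrovskiy, \emph{Rota's basis conjecture holds
asymptotically}, arXiv:2008.06045 (2020).

\bibitem{Qua24} K.~Quanrud, \emph{Quotient sparsification for submodular
functions}, Proc. ACM--SIAM Symposium on Discrete Algorithms (2024).

\bibitem{Sau24} L.~Sauermann, \emph{Rota's basis conjecture holds for random
bases of vector spaces}, European J. Combin. (2024).

\bibitem{Sch03} A.~Schrijver, \emph{Combinatorial optimization: polyhedra and
efficiency}, Springer, Berlin, 2003.

\end{thebibliography}
\end{document}
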